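\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,cite}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\res}{res}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\head}[1]{\par\bigskip{\noindent\bf #1}\par\nopagebreak\bigskip\nopagebreak}
\newcommand{\pf}{{\noindent\bf Proof.} }
\newcommand{\epf}{\qquad$\Box$\par\bigskip}

\title{Completeness theorem for the system of quasinormal modes of Kerr--de Sitter black holes}
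\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that the quasinormal modes of the Klein--Gordon equation on any subextremal Kerr--de Sitter black hole form a complete system. Their Cauchy data span a dense subspace of $C^\infty$, and hence of the energy space, on a slice that reaches both horizons. We also prove that a wave which starts away from the horizons and excites no quasinormal mode vanishes after a finite time.
\end{abstract}
\frenchspacing

\head{Introduction}

Our subject is the Klein--Gordon equation
\begin{equation}
\label{KG}
(\Box-\mu)u=0,\qquad \mu\in\RR,
\end{equation}
outside a Kerr--de Sitter black hole with mass $M>0$, rotation parameter $a$ and cosmological constant $\Lambda>0$. After a scaling and a reflection, $\Lambda=3$ and $a\ge0$. The only assumption is that the black hole is {\it subextremal}: the polynomial
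$$
\Delta(r)=(r^2+a^2)(1-r^2)-2Mr
$$
has four distinct real roots $r_0<0\le r_1<r_2<r_3$. The equation is considered on $\RR_t\times X$, where $X=[r_2,r_3]\times S^2_{\theta,\varphi}$. The coordinates are regular at the future event horizon $r=r_2$ and at the future cosmological horizon $r=r_3$ (see \S1).

A {\it quasinormal mode} (QNM) is a nonzero solution of the form
$$
u=e^{-i\omega t}(v_0+tv_1+\dots+t^lv_l),\qquad \omega\in\CC,\quad v_j\in C^\infty(X),
$$
with $\partial_\varphi u=imu$ for some {\it azimuthal number} $m\in\ZZ$. The QNMs are the eigenfunctions and associated functions of a non-self-adjoint problem. Their completeness is an old question in the theory of black hole perturbations (see \cite{Kokkotas,Ching,Beyer,Warnick22}).

The classical method is due to Keldysh \cite{Keldysh}. A functional that annihilates all modes turns the resolvent into an entire function, and one applies the Phragm\'en--Lindel\"of principle (PL) to it. For fixed $m$ our problem is two-dimensional and the available order of growth is $2$. So PL requires estimates on rays that cut the plane into angles smaller than $\pi/2$. Energy estimates cover only an upper half-plane, and the remaining angle is twice too large.

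Tumanov \cite{Tumanov} met an obstacle of this kind for the operator $-d^2/dx^2+cx^{2/3}$, where the order is also $2$. He replaced the resolvent by a scalar entire function and used the differential equation to control that function on an extra ray {\it inside} the bad sector. We use this idea, with two extra rays close to $\arg\omega=-\pi/4$ and $\arg\omega=-3\pi/4$. An estimate $O(e^{B|\omega|})$ on them is enough, because by the Paley--Wiener theorem it costs only a finite time delay.

We do not need these rays to avoid the quasinormal frequencies. Instead we split the angular spectrum in two. For the lower part, the radial Wronskian is bounded from below on the rays. The upper part lies on unbranched sheets. On each sheet the scalar function is a holomorphic quotient of two functions of exponential growth, and such a quotient can be estimated without locating the zeros of the denominator.

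Our main result is the following.

\begin{Theorem}
\label{th1}
For every subextremal Kerr--de Sitter black hole and every $\mu\in\RR$, the Cauchy data $(u,\partial_tu)|_{t=0}$ of the QNMs span a dense subspace of $C^\infty(X)\times C^\infty(X)$. In particular, they form a complete system in $H^{k+1}(X)\times H^k(X)$ for every $k\ge0$.
\end{Theorem}

Thus every smooth solution on $[0,\infty)\times X$ is a limit of finite sums of QNMs, with all derivatives, uniformly on bounded time intervals.

The second result concerns the dual question, whether a wave is determined by the modes it excites. Let $u_m$ be the azimuthal components of $u$, and let $\widehat u_m(\omega)=\int_0^\infty e^{i\omega t}u_m(t)\,dt$. These functions continue meromorphically to $\CC$ \cite{Vasy,PV}, and their principal parts are the QNMs excited by $u$.

\begin{Theorem}
\label{th2}
For every $d>0$ there is $T=T(M,a,d)$ with the following property. Let $u$ be a smooth solution of \eqref{KG} for $t\ge0$ whose Cauchy data are supported in $r_2+d\le r\le r_3-d$. If every $\widehat u_m$ extends to an entire function with values in $L_2(X)$, then $u=0$ for $t\ge T$. This applies, in particular, if $\|u(t)\|_{L_2(X)}$ decays faster than every exponential.
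\end{Theorem}

To our knowledge, neither statement was known for any rotating black hole. Expansions of waves in QNMs were obtained by Bony and H\"afner \cite{BH} for $a=0$, by Dyatlov \cite{Dy1,Dy2} for small $a$, by Vasy \cite{Vasy} for a large range of parameters, and by Petersen and Vasy \cite{PV} for the whole subextremal range. These expansions are asymptotic as $t\to\infty$. They do not give density, and they allow a remainder that decays faster than every exponential.

The earlier positive results on completeness that we know concern one-dimensional problems. Ching, Leung, Suen and Young \cite{Ching} treated potentials with discontinuities, and Beyer \cite{Beyer} treated the P\"oschl--Teller potential. Arnaudo, Carballo and Withers \cite{ACW} recently gave convergent mode sums for a fixed spherical harmonic on static backgrounds, including Schwarzschild--de Sitter. For $a\ne0$ no such reduction is available, since the angular operator depends on $\omega$ and is not self-adjoint.

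In the negative direction, Warnick \cite{Warnick15,Warnick22} showed that a solution need not be the sum of a series of QNMs: a wave can disappear through a horizon in finite time. Theorem \ref{th1} is about completeness in the sense of density, and we make no claim about convergence of series. Theorem \ref{th2} says that, for data supported away from the horizons, such disappearing waves are the only ones the QNMs can miss.

Several tools below are borrowed. Duality, division of entire functions and the Paley--Wiener theorem are combined as in Malgrange's work on exponential solutions \cite{Malgrange}. Rotation of the tortoise coordinate into the complex domain was used in \cite{Bachelot,SZ}. Integration over the separation constant was used in \cite{Dy1}.

\head{\S1 Some properties of the equation and of its separated form}

Write $\Delta=(r-r_1)(r-r_2)\Delta_1$. Comparing coefficients gives $r_0=-r_1-r_2-r_3$ and
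\begin{gather*}
\Delta_1(r)=(r-r_0)(r_3-r)=\Delta_1(0)-(r_1+r_2)r-r^2,\\
\Delta_1(0)=1-a^2-r_1^2-r_1r_2-r_2^2,\qquad a^2=r_1r_2\Delta_1(0).
\end{gather*}
The inequality $\Delta_1(r_2)>0$ gives $1>a^2+r_1^2+2r_1r_2+3r_2^2\ge a^2+6r_1r_2$. Also $\Delta<0$ for $r\ge1$. Hence
\begin{equation}
\label{par}
0<\Delta_1(r_2)<\Delta_1(r_1)<1,\qquad a^2\le r_1r_2,\qquad a^2<1/7,\qquad r_3<1.
\end{equation}

Set
$$
\sigma(r)=\frac{(r_2+r_3)r-2r_2r_3}{(r_3-r_2)r},\qquad
\varkappa(\theta)=1+a^2\cos^2\theta,\qquad w(\theta)=\frac{\sin^2\theta}{\varkappa(\theta)},
$$
so that $\sigma(r_2)=-1$, $\sigma(r_3)=1$ and $0\le w\le1$. We take the horizon-regular coordinates $(t_*,\phi_*)$ of \cite[\S1.1]{PV}, with $\sigma$ as the function called $f$ there, and put $t=t_*/(1+a^2)$, $\varphi=\phi_*-at$. Then
\begin{align*}
(r^2+a^2\cos^2\theta)\,\Box={}&\partial_r\Delta\partial_r-\partial_r\sigma\mathcal K-\sigma\mathcal K\partial_r-\frac{1-\sigma^2}{\Delta}\mathcal K^2\\
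&+\dv\varkappa\nabla+a^2w\,\partial_t^2+2a\,\partial_t\partial_\varphi .
\end{align*}
Here $\mathcal K=(r^2+a^2)\partial_t+a(1-r^2)\partial_\varphi$, and $\dv$, $\nabla$ refer to the round sphere.

\begin{Proposition}
\label{pCauchy}
For all data $\mathbf u=(u_0,u_1)\in C^\infty(X)^2$, equation \eqref{KG} has a unique smooth solution for $t\ge0$. The operators $\mathcal E(t)\mathbf u=(u(t),\partial_tu(t))$ are continuous and map $C^\infty(X)^2$ onto itself. Each norm $\|\mathcal E(t)\mathbf u\|_{C^k}$ grows at most exponentially in $t$.
\end{Proposition}
\pf On $[r_2,r_3]$ we have $r-r_0<4r_3$, and so
$$
\frac{1-\sigma^2}{\Delta}=\frac{4r_2r_3}{(r_3-r_2)^2r^2(r-r_0)(r-r_1)}>\frac{r_2}{r^3}.
$$
The coefficient of $\partial_t^2$ above is therefore less than $-r_2r+a^2<0$. Thus the slices $t=\mathrm{const}$ are spacelike on $X$, and also on a slightly larger shell $X'$. The hypersurfaces $r=r_2,r_3$ are null. The sign of the coefficient $-2\sigma(r^2+a^2)$ of $\partial_t\partial_r$ shows that future-directed causal curves cannot enter $X$ through them.

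Extend the data to $X'$. The local theory of wave equations gives a solution on $[-t_0,t_0]\times X$, with $t_0>0$ independent of the data. For $t\ge0$ this solution does not depend on the extension. By stationarity we get a semigroup of locally uniformly bounded operators on each $H^{k+1}(X)\times H^k(X)$, which gives the exponential bounds. Solvability for negative times shows that $\mathcal E(t)$ is onto for $t\le t_0$, and hence for all $t$.\epf

Fix $m\in\ZZ$. Let $\cH$ be the subspace of $L_2(S^2)$ with azimuthal number $m$, identified with $L_2((0,\pi),\sin\theta\,d\theta)$. On functions with this azimuthal number, \eqref{KG} reads $\sP(i\partial_t)u=0$, where $\sP(\omega)=\sR(\omega)+\sA(\omega)$ and
\begin{gather*}
\sR(\omega)=-\partial_r\Delta\partial_r-i\partial_r\sigma K-i\sigma K\partial_r-\frac{1-\sigma^2}{\Delta}K^2-2am\omega+\mu r^2,\\
K=(r^2+a^2)\omega-am(1-r^2),\\
\sA(\omega)=\sA_0+a^2\omega^2w,\qquad \sA_0=-\dv\varkappa\nabla+\mu a^2\cos^2\theta .
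\end{gather*}
The operator $\sA_0$ is self-adjoint in $\cH$. Since $\varkappa\ge1$, its eigenvalues, numbered by $n\ge|m|$, are at least $n(n+1)-|\mu|$. Elliptic regularity gives
\begin{equation}
\label{ell}
\|v\|_{C^k(S^2)}\le C(1+|\omega|)^{2k+2}\sum_{j=0}^{k+1}\|\sA(\omega)^jv\|_{\cH}.
\end{equation}

Fix $d>0$ so small that the discs $|r-r_j|\le d$, $j=2,3$, are disjoint and lie in $\re r>r_1$. Let $\mathfrak B$ be the space of $g\in C^\infty[r_2,r_3]$ whose restrictions to the parts of $[r_2,r_3]$ inside these discs extend holomorphically to the closed discs. Let $\|g\|_{(k)}$ be the sum of $\|g\|_{C^k}$ and the maximum of $|g|$ on the discs.

We use two letters for positive constants, and both may change from line to line. {\it The constants $B$ depend only on $M$, $a$ and $d$.} The constants $C$ may also depend on all other fixed objects, such as $m$, $\mu$, the data and the order of a derivative. The same holds for the constants in $O(\cdot)$ and for the thresholds in expressions like $n\gg1$. Thus for $n\gg1$ a bound $Cn^Ce^{Bn}$ can be written as $e^{Bn}$.

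\begin{Proposition}
\label{pGreen}
There are an entire function $\cW(\omega,\lambda)$ and an entire family of linear operators $\cG(\omega,\lambda):\mathfrak B\to C^\infty[r_2,r_3]$ such that
\begin{gather*}
(\sR(\omega)+\lambda)\,\cG g=\cW g,\\
|\cW|\le Ce^{B(|\omega|+|\lambda|^{1/2})},\qquad
\|\cG g\|_{C^k}\le Ce^{B(|\omega|+|\lambda|^{1/2})}\|g\|_{(k)}.
\end{gather*}
The same holds for $\cH$-valued $g$. If $\im\omega>0$ and $\cW(\omega,\lambda)\ne0$, then $(\sR(\omega)+\lambda)y=0$ has no nonzero bounded solution on $(r_2,r_3)$.
\end{Proposition}
\pf Put $\tau=1+|m|+|\mu|^{1/2}+|\omega|+|\lambda|^{1/2}$ and assume $\|g\|_{(k)}\le1$. In the variable $z=(r-r_j)/d$, the equation $(\sR+\lambda)y=g$ becomes
$$
z^2y''+z\Bigl(1-\nu_j+\sum_{l\ge1}p_lz^l\Bigr)y'+\sum_{l\ge1}q_lz^l\,y=\sum_{l\ge1}g_lz^l,\qquad
\nu_j=\frac{2iK(r_j)}{|\Delta'(r_j)|}.
$$
Cauchy's inequalities give $|p_l|\le B\tau$, $|q_l|\le B\tau^2$ and $|g_l|\le B$. The coefficients of a solution $\sum c_nz^n$ satisfy
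$$
n(n-\nu_j)c_n=g_n-\sum_{l<n}(lp_{n-l}+q_{n-l})c_l .
$$
Let $y_j$ be the solution with $g=0$, $c_0=1$, and let $\widetilde y_j$ be the solution with the given $g$ and $c_0=0$. In both cases $s_n=1+|c_0|+\dots+|c_n|$ satisfies
$$
s_n\le s_{n-1}\Bigl(1+\frac{B\tau(n+\tau)}{n|n-\nu_j|}\Bigr),\qquad\text{so}\qquad
s_n\le2\prod_{l=1}^n\Bigl(1+\frac\tau l\Bigr)\Bigl(1+\frac{B\tau}{|l-\nu_j|}\Bigr).
$$
In increasing order, the numbers $|l-\nu_j|$ are at least $\dist(\nu_j,\ZZ),\frac12,\frac22,\frac32,\dots$. The binomial series for $(1-\frac12)^{-x-1}$ shows that $\prod_{l\le n}(1+x/l)\le2^{n+x+1}$ for $x\ge0$. Hence the functions $c_n\sin\pi\nu_j$ are entire in $(\omega,\lambda)$ and bounded by $4^ne^{B\tau}$. So $y_j\sin\pi\nu_j$ and $\widetilde y_j\sin\pi\nu_j$ are entire in $(\omega,\lambda)$ and bounded by $e^{B\tau}$ for $|z|\le1/8$.

Fix $r_*\in(r_2,r_3)$. For $a>0$ we take the point given by Proposition \ref{pTort} below. Gronwall's inequality for the vector $(\tau y,y')$ extends the last bounds along the real axis to $r_*$. Cauchy's inequalities and the equation bound the derivatives. Define
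$$
\cW=(\sin\pi\nu_2\,\sin\pi\nu_3)^2\,(y_2y_3'-y_2'y_3)(r_*).
$$
Let $y=\widetilde y_j+\alpha_jy_j$ between $r_j$ and $r_*$, with $\alpha_2,\alpha_3$ chosen to make $y$ and $y'$ continuous at $r_*$. By Cramer's rule, $\cW y$ is a polynomial in $\sin\pi\nu_j$, in the functions $y_j\sin\pi\nu_j$ and $\widetilde y_j\sin\pi\nu_j$, and in their Cauchy data at $r_*$. We take this polynomial as $\cG g$. The construction applies without change to $\cH$-valued $g$.

If $\im\omega>0$ and $\cW\ne0$, then $\nu_j\notin\ZZ$ and $\re\nu_j<0$. The second Frobenius solution at $r_j$ behaves like $|r-r_j|^{\nu_j}$ and is unbounded. A bounded solution is therefore a multiple of both $y_2$ and $y_3$, so it is zero.\epf

\begin{Proposition}
\label{pCircle}
Let $(b_1,b_2)$ be one of the intervals $(9/4,7/3)$ and $(6,7)$. For $\tau\gg1$ and $a|\omega|\le\tau$ there is $\varrho\in(b_1\tau^2,b_2\tau^2)$ such that $\|(\lambda-\sA(\omega))^{-1}\|\le e^{B\tau}$ on the circle $|\lambda|=\varrho$.
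\end{Proposition}
\pf The operator $R_\tau=(\sA_0+3\tau^2)^{-1}$ has norm at most $1/(2\tau^2)$ and trace norm at most $2/\tau$. We have
$$
\sA(\omega)-\lambda=(I+\mathcal T)R_\tau^{-1},\qquad
\mathcal T=(a^2\omega^2w-\lambda-3\tau^2)R_\tau,\qquad \|\mathcal T\|_1\le8\tau+2|\lambda|/\tau .
$$
The entire function $D(\lambda)=\det(I+\mathcal T)$ satisfies $|D|\le e^{\|\mathcal T\|_1}$ and $\|(I+\mathcal T)^{-1}\|\le e^{\|\mathcal T\|_1}/|D|$ \cite[Theorem V.5.1]{GK}. At $\lambda_0=-3\tau^2$ we have $\|\mathcal T\|\le1/2$ and $\|\mathcal T\|_1\le2\tau$, so $|D(\lambda_0)|\ge e^{-4\tau}$.

We use the minimum modulus theorem \cite[Ch.~I, Theorem 11]{Levin}. It states that if $|D|\le e^A|D(\lambda_0)|$ for $|\lambda-\lambda_0|\le2eR$ and $0<\varepsilon<1$, then $|D|\ge e^{-(2+\log(3e/2\varepsilon))A}|D(\lambda_0)|$ for $|\lambda-\lambda_0|\le R$, outside discs whose radii sum to at most $4\varepsilon R$. With $R=10\tau^2$ and $\varepsilon=10^{-3}$, some circle in the required range misses these discs.\epf

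\head{\S2 Auxiliary results}

We start with two classical estimates.

\begin{Proposition}
\label{pDiv}
For every $\kappa\in(0,1)$ there is $b=b(\kappa)$ such that the following holds for all $A,R>0$.

{\rm(i)} Let $G$, $W$ and $G/W$ be holomorphic for $|z|\le R$, with $|G|,|W|\le e^A$. Suppose $|W(z_0)|\ge e^{-A}$ for some $|z_0|\le\kappa R$. Then $|G/W|\le e^{bA}$ for $|z|\le\kappa R$.

{\rm(ii)} Let $F$ be a holomorphic function with values in a Banach space in the half-disc $|z|\le R$, $\im z\ge0$. Suppose $\|F\|\le e^A$ there and $\|F\|\le1$ on the diameter. Then $\|F(z)\|\le e^{bA\im z/R}$ for $|z|\le\kappa R$.
\end{Proposition}
\pf (i) Let $v\ge0$ be the Poisson integral of $A-\log|W|$ over $|z|=R$. By subharmonicity, $\log|G/W|\le v$ and $v(z_0)\le A-\log|W(z_0)|\le2A$. Now apply Harnack's inequality to $v$.

(ii) The harmonic measure of the semicircle is at most $b\im z/R$ for $|z|\le\kappa R$, and $\log\|F\|$ is subharmonic.\epf

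Next we show that the tortoise coordinate can be rotated through the angle $\pi/3$ for all subextremal parameters. Denote
$$
V(r)=\frac{\Delta(r)}{(r^2+a^2)^2},\qquad \Sigma=\{x\in\CC:\ |\im x|\le\sqrt3\,|\re x|\}.
$$

\begin{Proposition}
\label{pTort}
Let $a>0$. There is $r_*\in(r_2,r_3)$ such that the solution of
\begin{equation}
\label{tort}
\frac{dr}{dx}=\frac{\Delta(r)}{r^2+a^2},\qquad r(0)=r_*,
\end{equation}
is holomorphic near $\Sigma$ and omits the values $\pm ia$. It tends uniformly to $r_2$ as $\re x\to-\infty$ and to $r_3$ as $\re x\to+\infty$. Moreover,
\begin{equation}
\label{Vbound}
a^2|V(r(x))|\le\frac{2}{3\pi},\qquad x\in\Sigma .
\end{equation}
\end{Proposition}
\pf 1) {\it Continuation to two half-planes.} We have
$$
dx=\sum_{j=0}^3\frac{\beta_j\,dr}{r-r_j},\qquad \beta_j=\frac{r_j^2+a^2}{\Delta'(r_j)},
$$
where $\beta_0,\beta_2>0$, $\beta_1,\beta_3<0$ and $\sum\beta_j=0$. The function $\psi=\sum\beta_j\log|r-r_j|$ is harmonic and proper on the Riemann sphere with the four roots removed. Its only critical points are $\pm ia$, and they share the critical value $\psi_*$.

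The topology of the level sets changes only at this value. Hence, with the roots added, $\{\psi>\psi_*\}$ consists of two simply connected domains $\Omega_1\ni r_1$ and $\Omega_3\ni r_3$. Likewise $\{\psi<\psi_*\}$ consists of $\Omega_0\ni r_0$ and $\Omega_2\ni r_2$. On $\Omega_j$ there is a holomorphic function $\zeta_j$ with $\log|\zeta_j|=(\psi-\psi_*)/\beta_j$. It is a proper map to the unit disc with one simple zero, so it is conformal.

On $(r_2,r_3)$ the function $x=\psi-\psi_*$ increases from $-\infty$ to $+\infty$. Let $r_*$ be its zero. For $j=2,3$ normalize $\zeta_j$ to be positive between $r_j$ and $r_*$. Then $r(x)=\zeta_j^{-1}(e^{x/\beta_j})$ continues the solution meromorphically to $\re x<0$ (for $j=2$) and to $\re x>0$ (for $j=3$). This continuation omits $\pm ia$ and has the stated limits.

2) {\it Continuation along the imaginary axis.} For $r=iy$,
\begin{equation}
\label{dximag}
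dx=\frac{Q+iP}{P^2+Q^2}\,dy,\qquad P=1+y^2,\quad Q=\frac{2My}{y^2-a^2}.
\end{equation}
By \eqref{par},
$$
\beta_1+\beta_2=\frac1{r_2-r_1}\Bigl(\frac{r_2^2+a^2}{\Delta_1(r_2)}-\frac{r_1^2+a^2}{\Delta_1(r_1)}\Bigr)\ge r_1+r_2\ge2a .
$$
Let $x(r)$ be the primitive in the upper half-plane with $x(r_*)=0$. On the four arcs of the extended real line between the roots, $\im x$ takes the values $0$, $\pi\beta_2$, $\pi(\beta_1+\beta_2)$ and $\pi(\beta_0+\beta_1+\beta_2)$. By \eqref{dximag}, $\im x(ia)>\im x(0)=\pi(\beta_1+\beta_2)$. So all these values, except $0$, are at least $2\pi a$.

The trajectory $v\mapsto r(iv)$ enters the upper half-plane for small $v>0$. It stays on the level $\psi=\psi_*$, hence away from the roots, and $v=\im x(r(iv))$. It can therefore approach neither $ia$ nor the extended real line before $v=2\pi a$. Negative $v$ are symmetric. Thus $r(x)$ is meromorphic and omits $\pm ia$ in the plane cut along $\{iv:\ |v|\ge2\pi a\}$.

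3) {\it Poles.} By \eqref{dximag},
$$
0<\psi(\infty)-\psi_*=\int_a^\infty\frac{Q\,dy}{P^2+Q^2}\le\int_0^\infty\frac{dy}{2P}=\frac\pi4 .
$$
Since $\psi$ decreases on $(r_3,\infty]$, this arc lies in $\Omega_3$, and $\zeta_3<0$ on it. So the poles of $r(x)$ are the points $\psi(\infty)-\psi_*+i\pi(2l+1)\beta_3$, $l\in\ZZ$. Moreover,
$$
0>\frac1{\beta_3}=-2r_3+2M\frac{r_3^2-a^2}{(r_3^2+a^2)^2}>-2 .
$$
At every pole, then, $|\im x|>\pi/2\ge2\re x>0$. Hence $\Sigma$ contains no poles.

4) {\it Proof of \eqref{Vbound}.} Let $x_0\in\Sigma$. The disc $|x-x_0|<\pi a$ misses the cuts, so in it $r(x)=a\tan\phi(x)$ with $\phi$ holomorphic. With the real numbers $\phi_j=\arctan(r_j/a)$ we have
$$
\frac{d\phi}{dx}=aV,\qquad V=\mathrm{const}\cdot\prod_{j=0}^3\sin(\phi-\phi_j).
$$
Regard $V$ as a function of $\phi$, and let $\phi^0=\phi(x_0)$. By symmetry assume $\im\phi^0\ge0$. For real $\alpha$ and $v_0,v\ge0$,
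$$
|\sin(\alpha+iv_0+iv)|^2=\sin^2\alpha+\sinh^2(v_0+v)\ge|\sin(\alpha+iv_0)|^2\cosh^2v,
$$
because $\sinh(v_0+v)\ge\sinh v_0\cosh v+\sinh v$. Hence $|V(\phi^0+iv)|\ge|V(\phi^0)|\cosh^4v$.

Suppose \eqref{Vbound} fails at $x_0$. Since $\int_0^\infty\cosh^{-4}v\,dv=2/3$, the curve
$$
x(v)=x_0+\int_0^v\frac{i\,dv'}{aV(\phi^0+iv')},\qquad v\ge0,
$$
has length at most $2/(3a|V(\phi^0)|)<\pi a$. So it stays in a compact part of the disc. But uniqueness for the differential equation gives $\phi(x(v))=\phi^0+iv$, which is unbounded. This is a contradiction.\epf

Since $14/(9\pi)<1/2$, we can define $\delta>0$ by $\arcsin\frac{14}{9\pi}=\frac\pi6-3\delta$. The two extra rays are
$$
\ell_+=\{\arg\omega=-\pi/4-\delta\},\qquad \ell_-=\{\arg\omega=-3\pi/4+\delta\}.
$$
Call $s>0$ {\it regular} if $|\sin\pi\nu_j|\ge1/2$ for $j=2,3$ at $\omega=is$. Each $\re\nu_j$ is a nonzero multiple of $s$, so each of the two conditions fails on a periodic set of density at most $1/3$. Hence every sufficiently long interval contains regular numbers.

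\begin{Lemma}
\label{lWr}
For $|\omega|\gg1$ we have $|\cW(\omega,\lambda)|\ge e^{-B|\omega|}$ in each of the following cases:

{\rm(a)} $a>0$, $\omega\in\ell_\pm$ and $|\lambda|\le\frac73a^2|\omega|^2$;

{\rm(b)} $\omega=is$ with $s$ regular, and $-a^2s^2-s\le\lambda\le B_0s^2$, where $B_0$ is any given constant depending only on $M$ and $a$.
\end{Lemma}
\pf We use the variable $x$ from \eqref{tort}. In case (b) only real $x$ are needed, so $a=0$ is allowed. The substitution
$$
Z=\sqrt{r^2+a^2}\,\exp\Bigl(i\int_{r_*}^r\frac{\sigma K}{\Delta}\,dr\Bigr)\,y
$$
turns $(\sR+\lambda)y=0$ into $Z_{xx}=q_0Z$, where
\begin{align*}
q_0&=-\frac{K^2}{(r^2+a^2)^2}+(\lambda-2am\omega+\mu r^2)V+\frac{(\sqrt{r^2+a^2})_{xx}}{\sqrt{r^2+a^2}}\\
&=-\omega^2+\lambda V+O(|\omega|).
\end{align*}
By Proposition \ref{pTort}, $q_0$ is holomorphic near $\Sigma$ and the remainder is uniform on $\Sigma$. So the solutions $Z_j$ corresponding to $y_j$ continue to $\Sigma$. Put $\omega^{(j)}=K(r_j)/(r_j^2+a^2)=\omega+O(1)$. Then $Z_2e^{i\omega^{(2)}x}$ is a holomorphic function of $r$ near $r_2$, and $Z_3e^{-i\omega^{(3)}x}$ is a holomorphic function of $r$ near $r_3$.

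Restrict to the line $x=e^{i\vartheta}z$, $z\in\RR$, with $\vartheta=\pm\pi/3$ for $\omega\in\ell_\pm$ and $\vartheta=0$ in case (b). The argument of $\omega e^{i\vartheta}$ is $\pi/12-\delta$, $11\pi/12+\delta$ or $\pi/2$, respectively. Therefore $Z_2$ decays exponentially as $z\to-\infty$, and $Z_3$ does so as $z\to+\infty$, together with their derivatives. They satisfy
$$
\frac{d^2Z}{dz^2}=qZ,\qquad q=-(\omega e^{i\vartheta})^2\bigl(1-\lambda V/\omega^2+O(|\omega|^{-1})\bigr).
$$

In case (a), \eqref{Vbound} gives $|\lambda V/\omega^2|\le14/(9\pi)$, so $|\arg(1-\lambda V/\omega^2)|\le\pi/6-3\delta$. On the other hand, $\arg(\omega e^{i\vartheta})^2=\pm(\pi/6-2\delta)$. Hence $\mp\im q\ge|\omega|^2/C$. In case (b), $V>0$ and \eqref{Vbound} give $\re q\ge s^2/2$. In all cases there is $\iota\in\{1,i,-i\}$ such that $\re(\iota q)\ge|\omega|^2/C$ on the whole line.

Let $I_j$ be the integral of $|Z_j'|^2+q|Z_j|^2$ over the half-line on which $Z_j$ decays, and let $\|Z_j\|$ be the $L_2$ norm on that half-line. Then $\re(\iota I_j)\ge|\omega|^2\|Z_j\|^2/C$. Integration by parts gives $I_2=Z_2'(0)\overline{Z_2(0)}$ and $I_3=-Z_3'(0)\overline{Z_3(0)}$. In particular $Z_j(0)\ne0$, and
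\begin{equation}
\label{Wlow}
|(Z_2'Z_3-Z_2Z_3')(0)|=|Z_2(0)Z_3(0)|\,\Bigl|\frac{I_2}{|Z_2(0)|^2}+\frac{I_3}{|Z_3(0)|^2}\Bigr|\ge\frac{|\omega|^2}{C}\|Z_2\|\,\|Z_3\| .
\end{equation}

On an interval of unit length,
\begin{equation}
\label{sob}
\max(|Z|+|Z'|)\le C(\|Z\|_{L_2}+\|Z''\|_{L_2}),
\end{equation}
so $|Z_j(0)|+|Z_j'(0)|\le C|\omega|^2\|Z_j\|$. The maximum principle, followed by Gronwall's inequality along a real segment and the circle $|r-r_j|=d$, gives
$$
1=|y_j(r_j)|\le\max_{|r-r_j|=d}|y_j|\le e^{B|\omega|}\bigl(|y_j(r_*)|+|y_j'(r_*)|\bigr).
$$
Hence $\|Z_j\|\ge e^{-B|\omega|}$. The left side of \eqref{Wlow} equals $\Delta(r_*)|(y_2y_3'-y_2'y_3)(r_*)|$. Finally, $|\sin\pi\nu_j|\ge1/2$: this is assumed in case (b), and in case (a) it holds because $|\im\nu_j|\to\infty$.\epf

We turn to the angular operator, and assume $a>0$ for the rest of this section. Lemma \ref{lWr} covers $|\lambda|\le\frac73a^2|\omega|^2$. The overlapping region $|\lambda|\ge2a^2|\omega|^2$ will be treated by a complex Liouville transformation. For $|\epsilon|\le1/2$ put
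$$
p=\sqrt{\frac{1-\epsilon w(\theta)}{\varkappa(\theta)}},\qquad
J(\epsilon)=\frac1\pi\int_0^\pi p\,d\theta,\qquad
\xi(\theta)=\frac1{J}\int_0^\theta p\,d\theta ,
$$
with the principal branch of the root. The function $\xi$ is odd, satisfies $\xi(\theta+\pi)=\xi(\theta)+\pi$, and fixes the multiples of $\pi/2$.

\begin{Proposition}
\label{pLiou}
We have $1/2<|J|<5/4$. In the strip $|\im\theta|\le1/2$ we have $|\epsilon w|<2/3$, and $\xi$ is holomorphic and univalent there. The image of this strip contains the strip $|\im\xi|\le1/72$. The preimage of the real axis is a graph over the real axis.
\end{Proposition}
\pf In the strip, $|\sin\theta|^2$ and $|\cos\theta|^2$ are at most $\cosh^2\frac12<1.28$, and $\re\cos^2\theta\ge-\sinh^2\frac12>-0.28$. Since $a^2<1/7$, we get $|\varkappa-1|<1/5$, $|\varkappa|>0.96$ and $|w|<4/3$. Consequently $|\epsilon w|<2/3$, and
$$
|p|>\sqrt{5/18}>\frac12,\qquad |\arg p|<\frac12\Bigl(\arcsin\frac23+\arcsin\frac15\Bigr)<\frac\pi6 .
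$$

For real $\theta$ the number $1-\epsilon w$ lies on the segment $[1,1-\epsilon]$. So $\sqrt{7/16}\le|p|\le\sqrt{3/2}$, and $\arg p$ stays in an interval of length at most $\pi/12$ with an endpoint at $0$. This interval also contains $\arg J$, and $1/2<|J|<5/4$. In the whole strip we obtain $|\xi'|>2/5$ and $|\arg\xi'|<\pi/4$, so $\re\xi'>1/4$. The strip is convex, hence $\xi$ is univalent.

The curve $\xi(\RR)$ is the graph of a function that vanishes at the multiples of $\pi/2$. Its slope lies in $[-\tan\gamma_1,\tan\gamma_2]$, where $\gamma_1,\gamma_2\ge0$ and $\gamma_1+\gamma_2\le\pi/12$. So for real $\theta$,
$$
|\im\xi|\le\frac\pi8(\tan\gamma_1+\tan\gamma_2)\le\frac\pi8\tan\frac\pi{12}<\frac19 .
$$
Along vertical segments $\im\xi$ increases at a rate greater than $1/4$. Therefore $\pm\im\xi>\frac18-\frac19=\frac1{72}$ on $\im\theta=\pm\frac12$. For $|v|\le1/72$ the level set $\im\xi=v$ thus meets each vertical segment exactly once. On this level set $\re\xi$ takes all real values, because $\xi(\theta+\pi)=\xi(\theta)+\pi$.\epf

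\begin{Lemma}
\label{lSheet}
For $n\gg1$ there are functions $\omega_n(\eta)$ and $\lambda_n(\eta)$, holomorphic for $|\eta|^2\le1/2$ and real for real $\eta$, such that
\begin{equation}
\label{sheet}
\omega_n=\frac{\eta\,(n+O(1))}{aJ(\eta^2)},\qquad a^2\omega_n^2=\eta^2\lambda_n,\qquad \frac{n^2}2\le|\lambda_n|\le5n^2,
\end{equation}
and the following holds.

{\rm(i)} The number $\lambda_n(\eta)$ is an algebraically simple eigenvalue of $\sA(\omega_n(\eta))$. Its Riesz projection $\Pi_n(\eta)$ satisfies $\|\Pi_n\|\le e^{Bn}$, and $\|\Pi_n\|\le Ce^{Bn|\im\eta|}$ for $|\eta|\le2/3$.

{\rm(ii)} If $\lambda$ is an eigenvalue of $\sA(\omega)$ with $|\lambda|\ge2a^2|\omega|^2$ and $|\lambda|\gg1$, then $(\omega,\lambda)=(\omega_n(\eta),\lambda_n(\eta))$ for exactly one pair $(n,\eta)$.
\end{Lemma}
\pf Let $\lambda\ne0$ and $\epsilon=a^2\omega^2/\lambda$, with $|\epsilon|\le1/2$. The equation $\sA(\omega)S=\lambda S$ reads
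\begin{equation}
\label{ang}
-\frac{(\varkappa\sin\theta\,S')'}{\sin\theta}+\Bigl(\frac{m^2\varkappa}{\sin^2\theta}+\mu a^2\cos^2\theta\Bigr)S=\lambda J^2\varkappa\,\xi'^2S .
\end{equation}
Take $\xi$ as the new variable and put $Y=\chi S$, where $\chi^2=\varkappa\,\xi'\sin\theta/\sin\xi$. The function $\chi$ is holomorphic and nonzero for $|\im\xi|\le1/72$, and it is even about $0$ and about $\pi$. The equation becomes
\begin{gather*}
-\frac{(\sin\xi\,Y_\xi)_\xi}{\sin\xi}+\frac{m^2}{\sin^2\xi}Y+\mathcal VY=\lambda J^2Y,\\
\mathcal V=\frac{(\sin\xi\,\chi_\xi)_\xi}{\chi\sin\xi}+m^2\Bigl(\frac1{\xi'^2\sin^2\theta}-\frac1{\sin^2\xi}\Bigr)+\frac{\mu a^2\cos^2\theta}{\varkappa\,\xi'^2}.
\end{gather*}
By parity, the singularities of $\mathcal V$ at $0$ and $\pi$ are removable. So $\mathcal V$ is holomorphic in $\epsilon$ and uniformly bounded for $\xi\in[0,\pi]$. It is real for real $\epsilon$.

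For both equations, the eigenfunctions are the solutions that are holomorphic at $0$ and at $\pi$. By Proposition \ref{pLiou}, continuation from $0$ to $\pi$ along real $\theta$ and along real $\xi$ gives the same result. Hence $\lambda$ is an eigenvalue of $\sA(\omega)$ if and only if $\lambda J^2$ is an eigenvalue of $\mathscr B+\mathcal V$, where $\mathscr B$ is the associated Legendre operator in $L_2((0,\pi),\sin\xi\,d\xi)$.

The operator $\mathscr B$ has simple eigenvalues $n(n+1)$ with real normalized eigenfunctions $Y_n^0$. The gaps grow like $n$ and $\mathcal V$ is bounded. So for $n\gg1$ the operator $\mathscr B+\mathcal V$ has a simple eigenvalue $k_n(\epsilon)^2=n(n+1)+O(1)$, holomorphic in $\epsilon$, with an eigenfunction $Y_n=Y_n^0+O(1/n)$ in $L_2$. The rest of its spectrum is uniformly bounded. Choose the root $k_n=n+O(1)$ and set
$$
\omega_n(\eta)=\frac{\eta\,k_n(\eta^2)}{aJ(\eta^2)},\qquad \lambda_n(\eta)=\frac{k_n(\eta^2)^2}{J(\eta^2)^2}.
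$$
This gives \eqref{sheet}. It also gives (ii): the pair $(\omega,\lambda)$ determines $\epsilon$, then $n$, and then $\eta=a\omega J/k_n$.

Let $S_n=Y_n/\chi$. Deforming the path of integration, we find
$$
\int_0^\pi S_n^2\sin\theta\,d\theta=J^2\int_0^\pi\frac{Y_n^2\sin\xi}{1-\epsilon w}\,d\xi .
$$
Since $|\epsilon w|<2/3$, we have $\re(1-\epsilon w)^{-1}>3/5$. So this expression has modulus greater than $1/8$ for $n\gg1$. The operator $\sA(\omega)$ is symmetric for the bilinear form $\int S\widetilde S\sin\theta\,d\theta$ and has one-dimensional eigenspaces. It follows that $\lambda_n$ is algebraically simple, that $\Pi_n$ is holomorphic, and that $\|\Pi_n\|\le8\|S_n\|_\cH^2$.

For real $\eta$ the substitution is real, so $\|S_n\|_\cH\le C$. For any $\eta$, inequality \eqref{sob} applied to $Y_n\sqrt{\sin\xi}$ shows that the Cauchy data of $S_n$ at $\pi/2$ are $O(n^2)$. The function $S_n$ is holomorphic in the rectangle $|\re\theta-\pi/2|\le\pi$, $|\im\theta|\le1/2$. Gronwall's inequality for \eqref{ang} gives $|S_n|\le e^{Bn}$ on the segment $\re\theta=\pi/2$ and on the boundary of the rectangle, and hence inside it. Thus $\|\Pi_n\|\le e^{Bn}$. The last bound in (i) follows from Proposition \ref{pDiv}(ii), applied in both half-discs.\epf

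Near $\eta=0$ we can use $\omega$ as the parameter. Indeed, $a\omega_n(\eta)/n$ converges uniformly to $\eta/J(\eta^2)$, and $|a\omega_n/n|\ge\frac34|\eta|$ for $n\gg1$. On a small disc independent of $n$, the derivative of $a\omega_n/n$ has real part at least $1/2$. Hence there is $c\in(0,1)$, depending only on $a$, with the following property. For $n\gg1$ and $|\omega|\le cn$, the equation $\omega_n(\eta)=\omega$ has exactly one root $\eta$. This root is holomorphic in $\omega$ and real for real $\omega$, and it satisfies
\begin{equation}
\label{eta}
|\eta|\le1/2,\qquad |\im\eta|\le2|\im\omega|/n .
\end{equation}
Square brackets will denote values at this root, as in $\lambda_n[\omega]$ and $\Pi_n[\omega]$.

\begin{Proposition}
\label{pSplit}
Let $N\gg1$ and $|\omega|\le cN$. The eigenvalues of $\sA(\omega)$ other than $\lambda_n[\omega]$, $n>N$, lie in the disc $|\lambda|\le5N^2$. The sum $\Pi^N(\omega)$ of their Riesz projections is holomorphic in $\omega$ and has rank at most $3N$. For $v\in\cH$,
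\begin{equation}
\label{expand}
v=\Pi^N(\omega)v+\sum_{n>N}\Pi_n[\omega]v .
\end{equation}
For every $k$ there is $l$ such that, for $n\gg1$ and $|\omega|\le cn$,
\begin{equation}
\label{terms}
\|\Pi_n[\omega]v\|_{C^k(S^2)}\le Cn^{-2}(1+|\omega|)^l\,e^{B|\im\omega|}\,\|v\|_{C^l(S^2)} .
\end{equation}
\end{Proposition}
\pf The first assertion follows from Lemma \ref{lSheet}(ii) and \eqref{sheet}. The eigenvalues $\lambda_n[\omega]$ are simple, distinct and holomorphic, and they tend to infinity. So $\Pi^N$ is locally given by an integral over a fixed contour. It is therefore holomorphic and of constant rank. At $\omega=0$ the rank is at most the number of $n\ge0$ with $n(n+1)-|\mu|\le5N^2$, which is at most $3N$.

The self-adjoint operator $\sA_0$ is bounded below, and its eigenvalues are simple, with $\lambda_n[0]=n(n+1)/J(0)^2+O(1)$. So its gaps tend to infinity. The Riesz projections of a bounded perturbation of such an operator sum strongly to the identity \cite[Ch.~V, Theorem 4.15a]{Kato}. This is \eqref{expand}.

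By \eqref{eta} and Lemma \ref{lSheet}(i), $\|\Pi_n[\omega]\|\le Ce^{B|\im\omega|}$. To obtain \eqref{terms}, apply \eqref{ell} to the eigenfunction $\Pi_nv=\lambda_n^{-k-2}\Pi_n\sA(\omega)^{k+2}v$.\epf

\head{\S3 Proof of the completeness theorem for the system of quasinormal modes}

Let $a>0$. The simpler case $a=0$ is treated at the end.

Call smooth data $\mathbf u=(u_0,u_1)$ {\it admissible} if they have a fixed azimuthal number $m$ and are polynomial in $r$ on each of the two sets $|r-r_j|\le d$. Fix admissible data and a continuous linear functional $f=(f_0,f_1)$ on $C^\infty(X)^2$. It is continuous in some $C^k$ norm, $k\ge2$. Take $l$ from \eqref{terms}.

By Proposition \ref{pCauchy} there is $\gamma>0$ such that $e^{-\gamma t}\|\mathcal E(t)\mathbf u\|_{C^{k+l}}$ decays exponentially. For $\im\omega\ge\gamma$, the transform $\widehat u(\omega)=\int_0^\infty e^{i\omega t}u(t)\,dt$ is then bounded and holomorphic with values in $C^{k+l}(X)$. Writing $\sP(\omega)=P_0+\omega P_1+\omega^2P_2$, we have
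$$
\sP(\omega)\widehat u(\omega)=g(\omega),\qquad g(\omega)=iP_1u_0+P_2(i\omega u_0-u_1).
$$
The function $g$ and all its angular derivatives are vector-valued functions of class $\mathfrak B$, with norms $O(1+|\omega|)$. Our scalar function is
$$
\Phi(\omega)=f_\omega(\widehat u(\omega)),\qquad f_\omega=f_0-i\omega f_1 .
$$
It is related to $h(t)=f(\mathcal E(t)\mathbf u)$ by
\begin{equation}
\label{hPhi}
\int_0^\infty e^{i\omega t}h(t)\,dt=\Phi(\omega)-f_1(u_0).
\end{equation}

Let $\Pi(\omega)$ be a holomorphic family of finite-rank Riesz projections of $\sA(\omega)$ in some domain. Let $\cW_\Pi$ be the operator $\cW(\omega,\sA(\omega))$ on the range of $\Pi$, and let $D_\Pi(\omega)=\det\cW_\Pi$. Where $D_\Pi\ne0$, define
\begin{equation}
\label{UPi}
U_\Pi(\omega)=\cW_\Pi^{-1}\,\frac1{2\pi i}\oint\cG(\omega,\lambda)\,(\lambda-\sA(\omega))^{-1}\Pi g\,d\lambda ,
\end{equation}
where the contour surrounds the eigenvalues belonging to $\Pi$. If $\cW(\omega,\cdot)$ has no zeros on or inside the contour, the factor $\cW_\Pi^{-1}$ may be replaced by $1/\cW(\omega,\lambda)$ under the integral sign. Applying $\sA(\omega)^j$ to \eqref{UPi} inserts a factor $\lambda^j$ there. So by \eqref{ell}, angular derivatives cost only powers of $|\omega|$ and $|\lambda|$ in the estimates below.

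The function $D_\Pi U_\Pi$ is holomorphic with values in $C^\infty(X)$. Writing $\sP=(\sR+\lambda)-(\lambda-\sA)$ under the integral, we get
\begin{equation}
\label{PU}
\sP(\omega)U_\Pi=\Pi g .
\end{equation}
Moreover,
\begin{equation}
\label{Uu}
U_\Pi=\Pi\widehat u\qquad\text{if }\im\omega\ge\gamma\text{ and }D_\Pi(\omega)\ne0 .
\end{equation}
Indeed, the difference of the two sides is a bounded solution of the homogeneous equation with values in the range of $\Pi$. In a basis that makes $\sA(\omega)$ triangular, its components vanish one after another by the last assertion of Proposition \ref{pGreen}.

For $n\gg1$ choose a regular $s_n\in[cn/4,cn/2]$. The operator $\sA(is_n)$ is self-adjoint and bounded below by $-a^2s_n^2-|\mu|$. By Lemma \ref{lWr}(b),
\begin{equation}
\label{anchor}
|\cW(is_n,\lambda)|\ge e^{-Bn}\quad\text{for all eigenvalues $\lambda$ of $\sA(is_n)$ with $|\lambda|\le5n^2$}.
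\end{equation}
In particular, $D_{\Pi^N}$ and $\cW(\omega_n(\eta),\lambda_n(\eta))$ do not vanish identically. So for $n,N\gg1$ the functions
$$
U^N(\omega)=U_{\Pi^N}(\omega),\qquad
U_n(\eta)=\frac{\cG(\omega_n,\lambda_n)\,\Pi_n\,g(\omega_n)}{\cW(\omega_n,\lambda_n)}
$$
are meromorphic for $|\omega|\le cN$ and for $|\eta|^2\le1/2$, respectively. Put
$$
\Phi^N(\omega)=f_\omega(U^N(\omega)),\qquad F_n(\eta)=f_{\omega_n(\eta)}(U_n(\eta)).
$$

\begin{Lemma}
\label{lMain}
There is $T=T(M,a,d)$ such that if the functions $\Phi^N$ and $F_n$ have no poles for $n,N\gg1$, then $h(t)=0$ for $t\ge T$.
\end{Lemma}
\pf {\bf Part I.} We show that $\Phi$ extends to an entire function.

By Proposition \ref{pGreen} and Lemma \ref{lSheet}, the numerator and denominator of $F_n$ are at most $e^{Bn}$ in modulus. By \eqref{anchor} and \eqref{eta}, the denominator is at least $e^{-Bn}$ in modulus at a point with $|\eta|\le1/2$. Since $F_n$ has no poles, Proposition \ref{pDiv}(i) gives
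\begin{equation}
\label{Fn}
|F_n(\eta)|\le e^{Bn},\qquad |\eta|\le2/3 .
\end{equation}

We improve this for $|\omega|$ small compared with $n$. For $\im\omega\ge\gamma$ and $|\omega|\le cn$, formulas \eqref{Uu} and \eqref{terms} give
$$
|F_n[\omega]|\le Cn^{-2}(1+|\omega|)^{l+1}e^{B\im\omega}.
$$
Consider $n^2F_n[\omega](\omega-i\gamma-i)^{-l-1}$ in the half-disc $|\omega-i\gamma|\le\frac34cn$, $\im\omega\le\gamma$. It is bounded by $C$ on the diameter, and by $e^{Bn}$ everywhere in view of \eqref{Fn}. By Proposition \ref{pDiv}(ii) it is bounded by $Ce^{B(\gamma-\im\omega)}$ where $|\omega|\le cn/2$. Altogether,
\begin{equation}
\label{tail}
|F_n[\omega]|\le Cn^{-2}e^{B|\omega|},\qquad |\omega|\le cn/2 .
\end{equation}

For $\im\omega\ge\gamma$, the expansion \eqref{expand} of $\widehat u$ converges in $C^k(X)$ by \eqref{terms}. Together with \eqref{Uu} this gives
\begin{equation}
\label{Phisum}
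\Phi(\omega)=\Phi^N(\omega)+\sum_{n>N}F_n[\omega].
\end{equation}
By \eqref{tail}, the right side is holomorphic for $|\omega|<cN/2$. As $N$ is arbitrarily large, $\Phi$ extends to an entire function.
\medskip

{\noindent\bf Part II.} We show that the order of $\Phi$ is at most $2$.

Let $|\omega|\le cN$ and $\Pi=\Pi^N$. By \eqref{expand} and \eqref{terms}, $\|\Pi g\|_{(k)}\le e^{BN}$. Take the circle with radius in $(6N^2,7N^2)$ given by Proposition \ref{pCircle} with $\tau=N$. Integrating over it, we see that $\|\cW_\Pi\|\le e^{BN}$, and that the integral in \eqref{UPi} is bounded by $e^{BN}$. The rank of $\Pi$ is at most $3N$. So the determinant $D_\Pi$ and the adjugate $D_\Pi\cW_\Pi^{-1}$ are bounded by $e^{BN^2}$. Hence
$$
|D_\Pi|\le e^{BN^2},\qquad |D_\Pi\Phi^N|\le e^{BN^2},\qquad |D_\Pi(is_N)|\ge e^{-BN^2},
$$
where the last inequality follows from \eqref{anchor}. Proposition \ref{pDiv}(i) gives $|\Phi^N|\le e^{BN^2}$ for $|\omega|\le cN/2$. With \eqref{Phisum} and \eqref{tail} we obtain $|\Phi(\omega)|\le Ce^{B|\omega|^2}$.
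\medskip

{\noindent\bf Part III.} We estimate $\Phi$ on the rays $\ell_\pm$ and apply PL.

Let $\omega\in\ell_\pm$, $|\omega|\gg1$, and $N=\lceil3|\omega|/c\rceil$. By continuity of $\Phi$ we may assume $D_{\Pi^N}(\omega)\ne0$. Take the circle $|\lambda|=\varrho$ given by Proposition \ref{pCircle} with $\tau=a|\omega|$ and
$$
\tfrac94a^2|\omega|^2<\varrho<\tfrac73a^2|\omega|^2 .
$$
By \eqref{sheet}, all eigenvalues inside it belong to $\Pi^N$. By Lemma \ref{lWr}(a), $|\cW|\ge e^{-B|\omega|}$ on and inside the circle. So these eigenvalues contribute to $\Phi^N(\omega)$ the term
$$
f_\omega\Bigl(\frac1{2\pi i}\oint_{|\lambda|=\varrho}\frac{\cG(\omega,\lambda)}{\cW(\omega,\lambda)}(\lambda-\sA(\omega))^{-1}g\,d\lambda\Bigr),
$$
whose modulus is at most $e^{B|\omega|}$.

At most $3N$ eigenvalues belonging to $\Pi^N$ lie outside the circle. By Lemma \ref{lSheet}(ii), each is of the form $\lambda_n(\eta)$ with $\omega_n(\eta)=\omega$ and $1\ll n\le N$. Here $|\eta|^2=a^2|\omega|^2/|\lambda_n|<4/9$. Such an eigenvalue contributes $F_n(\eta)$, which is bounded by \eqref{Fn}. Adding the terms \eqref{tail}, we conclude that
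$$
|\Phi(\omega)|\le Ce^{B|\omega|},\qquad\omega\in\ell_\pm .
$$

In the sector $\pi/8\le\arg\omega\le7\pi/8$ we have $\Phi=O(1+|\omega|)$. The rays $\ell_\pm$ cut the rest of the plane into three sectors, of openings $3\pi/8+\delta$, $\pi/2-2\delta$ and $3\pi/8+\delta$. All three are smaller than $\pi/2$. If $\arg\omega=\alpha$ bisects one of them, then $\Phi(\omega)\exp(-\sqrt2B\,e^{-i\alpha}\omega)$ has order at most $2$ and is bounded on the sides of that sector. By PL it is bounded inside. Thus $|\Phi(\omega)|\le Ce^{T|\omega|}$ in the whole plane, with $T=\sqrt2B$.

By \eqref{hPhi}, the Fourier transform of $e^{-\gamma t}h(t)\in L_2(0,\infty)$ is entire of exponential type at most $T$. The Paley--Wiener theorem gives $h(t)=0$ for $t\ge T$.\epf

{\noindent\bf Proof of Theorem \ref{th1}.} Let a continuous functional $f$ on $C^\infty(X)^2$ annihilate the Cauchy data of all QNMs. By the Hahn--Banach theorem it suffices to show that $f=0$.

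Take admissible data and a family $\Pi(\omega)$ as above, defined near a point $\omega^0$, with $D_\Pi\not\equiv0$. By \eqref{PU}, for every $j\ge0$ the function
$$
\res_{\omega=\omega^0}\,(\omega-\omega^0)^je^{-i\omega t}U_\Pi(\omega)
$$
solves \eqref{KG}. It is therefore a QNM or zero. Applying $f$ to its Cauchy data gives
$$
\res_{\omega=\omega^0}\,(\omega-\omega^0)^jf_\omega(U_\Pi(\omega))=0,\qquad j\ge0 .
$$
So $f_\omega(U_\Pi)$ has no poles. This applies directly to $\Phi^N$. It also applies to $F_n$. Indeed, $\lambda_n(\eta)$ is simple, so locally $\Pi_n(\eta)=\Pi(\omega_n(\eta))$ for a holomorphic family $\Pi$ of rank one, and then $U_n(\eta)=U_\Pi(\omega_n(\eta))$.

By Lemma \ref{lMain}, $f(\mathcal E(T)\mathbf u)=0$ for all admissible $\mathbf u$, with the same $T$. Products of polynomials in $r$ and spherical harmonics give admissible data whose span is dense in $C^\infty(X)^2$. Hence $f\circ\mathcal E(T)=0$. By Proposition \ref{pCauchy} the operator $\mathcal E(T)$ is onto, so $f=0$.\epf

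{\noindent\bf Proof of Theorem \ref{th2}.} We may decrease $d$ so that it satisfies the condition in \S1. The time $T$ in Lemma \ref{lMain} does not depend on $m$, so we may assume that $u$ has a fixed azimuthal number. Its data vanish near the horizons and are therefore admissible.

By \eqref{Uu} and analytic continuation, for $n,N\gg1$ we have
$$
U^N(\omega)=\Pi^N(\omega)\widehat u(\omega),\qquad U_n(\eta)=\Pi_n(\eta)\widehat u(\omega_n(\eta))
$$
as meromorphic functions with values in $L_2(X)$. The right sides are holomorphic, so $U^N$ and $U_n$ have no poles. Lemma \ref{lMain} then applies to every $f$. Taking for $f$ the evaluation of the first component at an arbitrary point of $X$, we get $u=0$ for $t\ge T$.\epf

{\noindent\bf The case $a=0$.} The evolution now preserves each spherical harmonic. In both theorems it suffices to consider admissible data proportional to a single one, with eigenvalue $\lambda=n(n+1)$. Then
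$$
\widehat u=\frac{\cG(\omega,\lambda)g}{\cW(\omega,\lambda)},\qquad
\Phi=\frac{f_\omega(\cG(\omega,\lambda)g)}{\cW(\omega,\lambda)} .
$$
As in the two proofs above, $\Phi$ has no poles. For $|\omega|\le R$ and $R\gg1$, its numerator and denominator are bounded by $e^{BR}$. By Lemma \ref{lWr}(b), $|\cW(is,\lambda)|\ge e^{-BR}$ for a regular $s\in[R/4,R/2]$. Proposition \ref{pDiv}(i) gives $|\Phi(\omega)|\le Ce^{T|\omega|}$ with $T=T(M,d)$. Hence $h(t)=0$ for $t\ge T$, and both proofs end as before.\qquad$\Box$

\end{document}
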